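\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{theoremmain}{Main Theorem}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Isom}{\mathrm{Isom}}

\begin{document}

\title{Marked length spectral rigidity for flat metrics in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}: We show that a compact, nonpositively curved, piecewise Euclidean complex of any dimension, with no free faces and with a closed geodesic of rank one, is determined by its marked length spectrum. It is determined among all compact, geodesically complete, locally $\CAT(0)$ spaces. So is every compact nonpositively curved cube complex without free faces. For products of rank one factors and a Euclidean space we find all spaces with the given spectrum, and we show that rigidity can fail.

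\section{Introduction}

Let $\Gamma$ be a nontrivial group. Write $\M(\Gamma)$ for the set of proper, geodesically complete $\CAT(0)$ spaces with a free, proper, cocompact isometric action of $\Gamma$, up to equivariant isometry. These are the universal covers of the compact, geodesically complete, nonpositively curved spaces with fundamental group $\Gamma$. The \emph{marked length spectrum} of $X\in\M(\Gamma)$ is
\[ \Lambda(X)=\{\ell_X(g)\}_{g\in\Gamma},\qquad \ell_X(g)=\inf_{x\in X}d(x,gx), \]
so $\ell_X(g)$ is the length of a closed geodesic of $X/\Gamma$ in the class of $g$. We call $X$ \emph{spectrally rigid} if no other element of $\M(\Gamma)$ has the same marked length spectrum.

Let $\Flat(\Gamma)\subset\M(\Gamma)$ consist of the \emph{piecewise flat} spaces, those which are locally isometric to Euclidean cones. Every finite nonpositively curved complex of Euclidean polytopes without free faces gives such a space. In particular, so does every closed nonpositively curved piecewise Euclidean manifold. An isometry has \emph{rank one} if it has an axis which bounds no flat half-plane. Our main result is the following.

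\begin{theoremmain}
If $X\in\Flat(\Gamma)$ and $\Gamma$ contains a rank one isometry of $X$, then $X$ is spectrally rigid.
\end{theoremmain}

There is no restriction on the dimension, and $\Gamma$ need not be hyperbolic. The competing space is not assumed to be piecewise flat, or a manifold, or homeomorphic to $X$.

We also treat products. Call $X\in\M(\Gamma)$ a \emph{rank one product} if $X=E\times X_1\times\dots\times X_k$, where $E$ is a Euclidean space (possibly a point), no $X_i$ is a line, and some finite index subgroup of $\Gamma$ acts factor by factor and induces a rank one isometry of each $X_i$. Then $E$ is the Euclidean de Rham factor, and $\Gamma$ acts on it by maps $v\mapsto A(g)v+c(g)$ with $A(g)$ orthogonal. For a cocycle $u\colon\Gamma\to E$ with respect to $A$, let $X_u$ be the same metric space with $c$ replaced by $c+u$. Let $\K(X)\subset H^1(\Gamma,E)$ be the space of classes which vanish on every cyclic subgroup.

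\begin{theorem}\label{T:products}
Let $X\in\Flat(\Gamma)$ be a rank one product. Then $[u]\mapsto X_u$ is a bijection from $\K(X)$ onto $\{Y\in\M(\Gamma)\mid\Lambda(Y)=\Lambda(X)\}$. In particular, $X$ is spectrally rigid if $A(\Gamma)$ is finite.
\end{theorem}

\begin{corollary}\label{C:classes}
A space $X\in\Flat(\Gamma)$ is spectrally rigid in each of these cases:
\begin{enumerate}
\item[(a)] $\Gamma$ is Gromov hyperbolic;
\item[(b)] $X/\Gamma$ is a cube complex, with its standard piecewise Euclidean metric;
\item[(c)] $X/\Gamma$ is a $2$--complex of Euclidean polygons in which every edge lies in at least two faces.
\end{enumerate}
\end{corollary}

The rank one hypothesis in the Main Theorem cannot simply be deleted.

\begin{theorem}\label{T:example}
There are uncountably many pairwise non-isometric compact, geodesically complete, nonpositively curved, piecewise flat spaces of dimension five with the same marked length spectrum.
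\end{theorem}

Spectral rigidity is well understood on surfaces. Otal \cite{Otal} and Croke \cite{Croke} proved it for negatively curved Riemannian metrics. It was extended to nonpositive curvature in \cite{CFF}, to negatively curved cone metrics in \cite{HP}, and to Anosov metrics in \cite{GLP}. After work of Duchin--Leininger--Rafi \cite{DLR} on quadratic differentials, Bankovic and Leininger \cite{BL} proved that nonpositively curved Euclidean cone metrics on a surface are distinguished from one another by their spectra. Their theorem is our starting point. The question and the conjecture which end their paper were settled in \cite{Con} and \cite{DELS}.

Much less is known in higher dimensions. Burns and Katok \cite{BK} conjectured rigidity for all closed negatively curved Riemannian manifolds. This is known when one metric is locally symmetric \cite{Ham} and when the two metrics are close \cite{GL}. Corollary~\ref{C:classes}(a) proves the piecewise flat counterpart of their conjecture; we do not prove the smooth conjecture. For singular spaces there are results on trees \cite{CuM}, and on several families of $2$--complexes \cite{ChM,CL,Wu}. Higher rank Euclidean buildings are rigid by a theorem of Leeb \cite{Leeb}. Beyrer and Fioravanti \cite{BeF} treat cube complexes with the $\ell^1$ metric, which has a different length spectrum from the $\CAT(0)$ metric.

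The proof in \cite{BL} rests on geodesic currents, a tool special to surfaces. We use convexity instead. Given $X$ and $Y$ with the same spectrum, we match their Busemann functions and let $\delta(x,y)$ be the largest discrepancy between the values at $x\in X$ and at $y\in Y$. This part follows known ideas. The passage from lengths to cross ratios goes back to Otal; see \cite{Ricks} for rank one spaces. The function $\delta$ is a version of Biswas's distance between M\"obius metrics \cite{Bis}, which builds on Bourdon \cite{Bou} and was carried over to nonpositive curvature in \cite{IM}. In general, minimizing $\delta$ is only known to produce a rough isometry.

The new point is that $\delta$ is \emph{jointly} convex on $X\times Y$ when $X$ is piecewise flat. The reason is that a geodesic can always be continued through the singularities so that a thin flat triangle travels along with it. The minimum set of $\delta$ is then convex, and we show that it is the graph of an isometry.

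Section~\ref{sec:flat} describes piecewise flat spaces and proves the convexity criterion. Section~\ref{sec:rankone} collects facts on rank one isometries, and Section~\ref{sec:delta} uses them to construct $\delta$. We prove the Main Theorem in Section~\ref{sec:main} and the other three results in Section~\ref{sec:products}. Section~\ref{sec:questions} contains a conjecture and a question.

\section{Piecewise flat spaces and their geodesics}\label{sec:flat}

\subsection{$\CAT(0)$ geometry}

From now on $X$ and $Y$ are proper, geodesically complete $\CAT(0)$ spaces, with metrics $d,d'$ and base points $o,o'$. Our general reference is \cite{BH}. We write $\overline X=X\cup\partial X$ for the visual compactification and $b_\xi$ for the Busemann function of $\xi\in\partial X$ which vanishes at $o$. It depends continuously on $\xi$. If $p_n\to\xi$, then $d(\cdot,p_n)-d(o,p_n)\to b_\xi$ locally uniformly. A prime marks the corresponding object in $Y$.

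Any two points of $X$ lie on a line, so a bounded convex function on $X$ is constant. It follows that a cocompact action is \emph{minimal}: it preserves no nonempty proper closed convex subset. It also follows that an isometry with bounded displacement is a Clifford translation, and so is trivial if $X$ has no Euclidean factor \cite[II.6.15]{BH}. We will need the following result; see \cite{AB} and \cite[Proposition 3.15]{CM2}.

\begin{theorem}\label{T:nofixed}
Let $X\in\M(\Gamma)$, and write $X=E\times W$ with $E$ the Euclidean de Rham factor. Then $\Gamma$ has no finite orbit in $\partial W$.
\end{theorem}

\begin{lemma}\label{L:goodtimes}
Let $c'\colon\R\to Y$ be a constant speed geodesic. For all $a\in\R$ outside a countable set, every function $t\mapsto d'(q,c'(t))$ with $q\ne c'(a)$ is differentiable at $a$.
\end{lemma}

\begin{proof}
Each of these functions is convex, so it is differentiable off a countable set. Discard these sets for all $q$ in a countable dense subset of $Y$. By the first variation formula, the one-sided derivatives at $a$ are given by cosines of angles at $c'(a)$, and these depend continuously on $q\neq c'(a)$ \cite[II.3.3, II.3.6]{BH}. So they agree for all $q\ne c'(a)$.
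\end{proof}

\subsection{Flat triangles}

Precisely, $X$ is \emph{piecewise flat} if every $z\in X$ has a ball $B(z,r)$ on which the law of cosines holds:
\begin{equation}\label{E:cosines}
d(p,q)^2=d(z,p)^2+d(z,q)^2-2\,d(z,p)\,d(z,q)\cos\angle_z(p,q).
\end{equation}
We call such a ball a \emph{cone ball}. It is isometric to the $r$--ball about the tip of the Euclidean cone over the space of directions $\Sigma_z$. The space $\Sigma_z$ is $\CAT(1)$ and geodesically complete \cite[\S5]{LN}, so any geodesic in $\Sigma_z$ of length less than $\pi$ extends to a geodesic of length $\pi$.

Condition \eqref{E:cosines} passes to convex subsets, and hence to factors of a product. It holds in Euclidean polyhedral complexes with finitely many shapes, and such a complex, if nonpositively curved, is geodesically complete when it has no free faces; see \cite[I.7, II.5.10]{BH}.

\begin{lemma}\label{L:triangles}
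Let $X$ be piecewise flat, and let $c$ and $\sigma_0$ be unit speed segments issuing from $x$ at angle $\theta$. There is a ray $\sigma$, sharing an initial segment with $\sigma_0$, such that for every $T>0$
\[ d(c(s),\sigma(T))^2=T^2+s^2-2sT\cos\theta \]
for all $s>0$ which are sufficiently small in terms of $T$.
\end{lemma}

\begin{proof}
If $\theta=0$, then $c$ and $\sigma_0$ share an initial segment, and any ray extending $c$ works. If $\theta=\pi$, any ray extending $\sigma_0$ works. Assume $0<\theta<\pi$.

Call a segment $\sigma\colon[0,T]\to X$ \emph{good} if it shares an initial segment with $\sigma_0$ and, for some $s>0$, the convex hull of $x,c(s),\sigma(T)$ is isometric to a Euclidean triangle. Short initial segments of $\sigma_0$ are good, and so are initial segments of good segments. By Zorn's lemma there is a maximal geodesic $\sigma\colon[0,T_*)\to X$ whose compact initial segments are all good. It suffices to show that $T_*=\infty$.

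Suppose not. Let $z=\lim_{t\to T_*}\sigma(t)$ and let $B=B(z,r)$ be a cone ball. Choose $0<t_0<T<T_*$ with $\sigma(t_0)\in B$, and a flat triangle $\Delta$ showing that $\sigma|_{[0,T]}$ is good. Take $q\in\Delta\cap B$ close to $\sigma(t_0)$ and not on $\sigma$. The points $\sigma(t_0),\sigma(T),q$ span a nondegenerate flat triangle $\Delta_0\subset\Delta\cap B$. The directions from $z$ to $\sigma(t_0)$ and to $q$ are distinct and less than $\pi$ apart. Extend the arc from the first to the second to a geodesic of length $\pi$ in $\Sigma_z$. The cone over it meets $B$ in a flat half-disk $H$. The diameter of $H$ continues $\sigma$ beyond $z$, and $H\supset\Delta_0$ by convexity.

Lay out $\Delta$ and $H$ in the upper half of $\R^2$, with $\sigma(t)$ at $(t,0)$. The two layouts agree on $\Delta_0$. Let $\Delta_s\subset\R^2$ be the triangle with vertices
\[ (0,0),\qquad (s\cos\theta,s\sin\theta),\qquad (T_*+r/2,0), \]
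and fix $t_0<t_1<t_2<T$. For small $s$, the part of $\Delta_s$ with first coordinate at most $t_2$ lies in $\Delta$, the part with first coordinate at least $t_1$ lies in $H$, and their overlap lies in $\Delta_0$. So we obtain a map $\Delta_s\to X$ which is locally an isometric embedding. It sends segments to local geodesics, which in a $\CAT(0)$ space are geodesics. It is therefore an isometric embedding, and its base is a good segment extending $\sigma$ beyond $z$. This contradicts maximality.
\end{proof}

\subsection{Radial functions and convexity}

Call a function $f$ on $X$ \emph{radial} if it is convex and $1$--Lipschitz, and for each $p$ there is $q\ne p$ with $f(q)=f(p)+d(p,q)$. Then $f$ increases at unit speed on $[p,q]$. By convexity, it increases at unit speed on \emph{every} ray which shares an initial segment with $[p,q]$. The next proposition is the only place where piecewise flatness is used.

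\begin{proposition}\label{P:convex}
Let $X$ be piecewise flat. If $\delta\colon X\times Y\to\R$ is radial in each variable separately, then $\delta$ is convex on $X\times Y$.
\end{proposition}

\begin{proof}
A geodesic in $X\times Y$ is a pair $(c,c')$ of constant speed geodesics. We must show that $\phi(t)=\delta(c(t),c'(t))$ is convex. This is clear if $c$ or $c'$ is constant, so assume that neither is and that $c$ has unit speed.

By compactness, the domain can be divided into finitely many closed intervals $I$ such that $c(I)\subset B(z,r)$, where $z$ is an endpoint of $c(I)$ and $B(z,2r)$ is a cone ball. Extend $c'$ to a line. Limits of convex functions are convex, so it is enough to treat $c'(\cdot+\tau)$ in place of $c'$ for a sequence $\tau\to0$. We may thus assume that the conclusion of Lemma~\ref{L:goodtimes} holds at each division point.

Given a time $a$, let $\sigma$ be any ray from $c(a)$ on which $\delta(\cdot,c'(a))$ increases at unit speed. For $T>0$ put
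\[ f_T(t)=\delta(\sigma(T),c'(t)),\qquad h_T(t)=d(\sigma(T),c(t)). \]
Both functions are convex. Since $\delta$ is $1$--Lipschitz in the first variable,
\begin{equation}\label{E:barrier}
\phi\geq f_T-h_T,\quad\text{with equality at }a.
\end{equation}

\emph{Step 1: $\phi(t)+t^2/r$ is convex on $I$.} For $a\in I$ we have $\sigma(r)\in B(z,2r)$, so by \eqref{E:cosines} the function $h_r^2$ is a monic quadratic polynomial on $I$. Hence $h_r$ is smooth near $a$ in $I$, with $h_r''\le1/h_r\le2/r$. By \eqref{E:barrier}, the continuous function $\phi(t)+t^2/r$ is supported from below, near each of its points, by a convex function. So it is convex.

\emph{Step 2: $\phi$ is convex on $I$.} By Step 1, $\phi$ has a second order Taylor expansion at almost every interior point $a$ of $I$, and it suffices to show that $\phi''(a)\ge0$ at these points. Choose $\sigma$ using Lemma~\ref{L:triangles}, applied to the part of $c$ after time $a$, and let $\theta$ be the angle between the two. Fix $T>r$.

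The convex function $h_T$ is at most $T-r+h_r$, with equality at $a$. So it is differentiable at $a$, and Lemma~\ref{L:triangles} gives $h_T'(a)=-\cos\theta$. The convex function $f_T$ is at most $\phi+h_T$, with equality at $a$. So it is differentiable at $a$, with derivative $\phi'(a)-\cos\theta$, and it lies above its tangent line. For small $s>0$, \eqref{E:barrier} and Lemma~\ref{L:triangles} now give
\begin{align*}
\phi(a+s)&\ge\phi(a)+T+(\phi'(a)-\cos\theta)s-\sqrt{T^2+s^2-2sT\cos\theta}\\
&\ge\phi(a)+\phi'(a)s-\frac{s^2}{2T}.
\end{align*}
Thus $\phi''(a)\ge-1/T$. Let $T\to\infty$.

\emph{Step 3: the division points.} Let $a$ be an interior division point. Since $\delta(c(a),\cdot)$ is radial, there is $q\ne c'(a)$ with $\delta(c(a),q)=\phi(a)+d'(q,c'(a))$. Then
\[ \phi(t)\ge\delta(c(t),q)-d'(q,c'(t)),\quad\text{with equality at }a. \]
The first term on the right is convex, and the second is differentiable at $a$. So the left derivative of $\phi$ at $a$ is at most the right derivative. With Step 2, this shows that $\phi$ is convex.
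\end{proof}

\section{Rank one isometries}\label{sec:rankone}

\subsection{Rank one lines}

A line is \emph{rank one} if it bounds no flat half-plane. The attracting and repelling endpoints of a rank one isometry $a$ are denoted $a^+$ and $a^-$. We use the following facts from \cite[Lemmas III.3.1--III.3.3]{Bal}.

\begin{theorem}\label{T:ballmann}
Let $\sigma$ be a rank one line in $X$.
\begin{enumerate}
\item[(i)] There are $R>0$ and neighborhoods $U,V\subset\overline X$ of the endpoints of $\sigma$ such that every point of $U$ is joined to every point of $V$ by a geodesic. Each such geodesic meets $B(\sigma(0),R)$, and is rank one if it is a line.
\item[(ii)] If isometries $g_n$ satisfy $g_no\to\sigma(\infty)$ and $g_n^{-1}o\to\sigma(-\infty)$, then for large $n$ they have axes whose endpoints converge to those of $\sigma$.
\item[(iii)] If $a$ is a rank one isometry, then $a^+$ is joined to every other point of $\partial X$ by a line, and every such line is rank one.
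\end{enumerate}
\end{theorem}

If $\xi,\eta\in\partial X$ are joined by a line, then $b_\xi+b_\eta$ attains its minimum $m(\xi,\eta)$ at each point of each such line. Put
\[ P_{\xi\eta}=b_\xi+b_\eta-m(\xi,\eta)\ge0. \]
This function does not depend on the base point.

\begin{lemma}\label{L:limits}
Let $\xi,\eta$ be the endpoints of a rank one line.
\begin{enumerate}
\item[(a)] The function $m$ is defined near $(\xi,\eta)$ and continuous at $(\xi,\eta)$.
\item[(b)] If points of $X$ satisfy $p_n\to\xi$ and $q_n\to\eta$, then
\[ d(p_n,q_n)-d(o,p_n)-d(o,q_n)\to m(\xi,\eta). \]
\item[(c)] If $g_no\to\xi$ and $g_n^{-1}o\to\eta$, then $g_n$ has rank one for large $n$, and $\ell_X(g_n)-d(o,g_no)\to m(\xi,\eta)$. Moreover, for all $x_1,x_2\in X$,
\begin{equation}\label{E:twopoint}
d(x_1,g_nx_2)-d(o,g_no)\to b_\xi(x_1)+b_\eta(x_2).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The left side of \eqref{E:twopoint} equals
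\[ \big[d(x_1,g_nx_2)-d(o,g_nx_2)\big]+\big[d(x_2,g_n^{-1}o)-d(o,g_n^{-1}o)\big], \]
which proves \eqref{E:twopoint}. For the three limits involving $m$, consider the functions of $x$ given by
\begin{gather*}
b_{\xi_n}(x)+b_{\eta_n}(x),\quad\text{where }(\xi_n,\eta_n)\to(\xi,\eta),\\
d(x,p_n)+d(x,q_n)-d(o,p_n)-d(o,q_n),\qquad d(x,g_nx)-d(o,g_no).
\end{gather*}
Each sequence converges locally uniformly to $b_\xi+b_\eta$. The minima are attained, respectively, on a line from $\eta_n$ to $\xi_n$, on $[p_n,q_n]$, and on an axis of $g_n$. By Theorem~\ref{T:ballmann}, these geodesics meet a fixed ball for large $n$, and the axes are rank one. So the minima converge to $m(\xi,\eta)$.
\end{proof}

\subsection{Two actions of one group}\label{sec:setting}

To handle products later, we allow groups which are not discrete. Through the end of Section~\ref{sec:delta} we assume:
\begin{enumerate}
\item[$(*)$] $G$ is a locally compact group acting continuously, properly and cocompactly by isometries on $X$ and on $Y$. It contains a rank one isometry of $X$, and has no finite orbit in $\partial X$.
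\end{enumerate}
The correspondence $go\leftrightarrow go'$ is then a quasi-isometry. An isometry of a proper $\CAT(0)$ space has rank one exactly when its orbits are Morse quasi-geodesics \cite{BF,ChS}. So the same elements of $G$ have rank one on $X$ and on $Y$. Two such elements have the same attracting point exactly when their forward orbits are at finite Hausdorff distance, and this too holds in $X$ if and only if it holds in $Y$.

We can therefore regard the set $\Omega$ of attracting points of rank one elements as a $G$--invariant subset of both $\partial X$ and $\partial Y$. It is infinite. Any two distinct points of $\Omega$ are joined by a rank one line in each space. For $\xi,\eta\in\Omega$, say that a sequence $g_n\in G$ has \emph{type} $(\xi,\eta)$ if $g_no\to\xi$ and $g_n^{-1}o\to\eta$ in $\overline X$, and likewise in $\overline Y$.

\begin{lemma}\label{L:types}
\begin{enumerate}
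\item[(a)] $\Omega$ is dense in $\partial X$ and in $\partial Y$.
\item[(b)] If $g_n$ has type $(\xi,\alpha)$, $h_n$ has type $(\eta,\beta)$, and $\alpha\ne\beta$, then $g_nh_n^{-1}$ has type $(\xi,\eta)$.
\item[(c)] Every pair in $\Omega\times\Omega$ is the type of some sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue in $X$; the same arguments apply in $Y$.

(a) Given $\zeta\in\partial X$, choose $g_n$ with $g_no\to\zeta$ and with $g_n^{-1}o$ converging to some $\eta$. Take $\xi\in\Omega\setminus\{\eta\}$. By Theorem~\ref{T:ballmann}, the rays from $g_n^{-1}o$ to $\xi$ pass boundedly close to $o$. So the rays from $o$ to $g_n\xi$ pass boundedly close to $g_no$, and $g_n\xi\to\zeta$.

(b) The segments $[g_n^{-1}o,h_n^{-1}o]$ pass boundedly close to $o$. So $[o,g_nh_n^{-1}o]$ passes boundedly close to $g_no$, and $g_nh_n^{-1}o\to\xi$. By symmetry, $h_ng_n^{-1}o\to\eta$.

(c) Let $a_1,a_2$ have rank one, and choose $h\in G$ with $h^{-1}a_2^-\ne a_1^-$. Then $a_1^n$ has type $(a_1^+,a_1^-)$ and $a_2^nh$ has type $(a_2^+,h^{-1}a_2^-)$. Apply (b).
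\end{proof}

\section{Cross ratios and distances}\label{sec:delta}

In this section we assume $(*)$, and also that $\ell_X(g)=\ell_Y(g)$ for every rank one element $g\in G$.

\subsection{Matching Busemann functions}

\begin{proposition}\label{P:matching}
There are constants $k(\xi)$, $\xi\in\Omega$, such that the functions
\[ D_\xi(x,y)=b'_\xi(y)-b_\xi(x)+k(\xi) \]
have the following properties, for all distinct $\xi,\eta\in\Omega$.
\begin{enumerate}
\item[(a)] $D_\xi(x,y)+D_\eta(x,y)=P'_{\xi\eta}(y)-P_{\xi\eta}(x)$.
\item[(b)] If $g_n$ has type $(\xi,\eta)$, then
\[ d'(y_1,g_ny_2)-d(x_1,g_nx_2)\to D_\xi(x_1,y_1)+D_\eta(x_2,y_2). \]
\item[(c)] $D_{g\xi}(gx,gy)=D_\xi(x,y)$ for all $g\in G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $K=m-m'$ and $e(g)=d'(o',go')-d(o,go)$. By Lemma~\ref{L:limits}(c) and the equality of lengths,
\begin{equation}\label{E:K}
e(g_n)\to K(\xi,\eta)\quad\text{whenever $g_n$ has type $(\xi,\eta)$ and $\xi\ne\eta$.}
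\end{equation}
Let $\xi,\eta,\alpha,\beta\in\Omega$ be distinct. Take $g_n$ of type $(\xi,\alpha)$ and $h_n$ of type $(\eta,\beta)$. Lemma~\ref{L:limits}(b), applied to $g_n^{-1}o$ and $h_n^{-1}o$ and then to the corresponding points of $Y$, gives
\[ e(g_nh_n^{-1})-e(g_n)-e(h_n)\to-K(\alpha,\beta). \]
By \eqref{E:K} and Lemma~\ref{L:types}(b), it follows that
\[ K(\xi,\eta)+K(\alpha,\beta)=K(\xi,\alpha)+K(\eta,\beta). \]
Since $K$ is symmetric, this identity shows that
\[ k(\xi)=\tfrac12\big(K(\xi,\alpha)+K(\xi,\beta)-K(\alpha,\beta)\big) \]
does not depend on the distinct points $\alpha,\beta\in\Omega\setminus\{\xi\}$. Computing $k(\xi)$ with $\eta,\alpha$ and $k(\eta)$ with $\xi,\alpha$, we find $k(\xi)+k(\eta)=K(\xi,\eta)$. This is (a), and (b) follows from \eqref{E:twopoint} and \eqref{E:K}.

For (c), fix $g,x,y$ and let $F(\xi)=D_{g\xi}(gx,gy)-D_\xi(x,y)$. By (a), $F(\xi)+F(\eta)=0$ for all distinct $\xi,\eta$. As $\Omega$ has at least three points, $F=0$.
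\end{proof}

\subsection{The distance from a point of $X$ to a point of $Y$}

Define
\[ \delta(x,y)=\sup_{\xi\in\Omega}D_\xi(x,y). \]

\begin{proposition}\label{P:delta}
The function $\delta$ is finite, $G$--invariant, and radial in each variable. It satisfies $\delta=\sup_\xi(-D_\xi)$, so $\delta\ge0$, and
\begin{equation}\label{E:distortion}
|d'(y_1,y_2)-d(x_1,x_2)|\le\delta(x_1,y_1)+\delta(x_2,y_2).
\end{equation}
\end{proposition}

\begin{proof}
Invariance follows from Proposition~\ref{P:matching}(c). Fix $(x,y)$.

For $\omega\in\Omega$, the function $\zeta\mapsto P'_{\zeta\omega}(y)$ is continuous on $\partial Y\setminus\{\omega\}$, by Theorem~\ref{T:ballmann}(iii) and Lemma~\ref{L:limits}(a). So it is bounded outside any neighborhood of $\omega$. By Proposition~\ref{P:matching}(a),
\begin{equation}\label{E:upper}
D_\xi(x,y)+D_\omega(x,y)\le P'_{\xi\omega}(y)\qquad(\xi\in\Omega\setminus\{\omega\}).
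\end{equation}
Using two points $\omega$ with disjoint neighborhoods, we see that $\delta(x,y)<\infty$.

Next, extend the ray from $y$ to $\omega$ backwards to a line, with other endpoint $\zeta$. Then $P'_{\zeta\omega}(y)=0$. Choose $\xi_n\in\Omega$ converging to $\zeta$ in $\partial Y$. By \eqref{E:upper}, $\liminf(-D_{\xi_n}(x,y))\ge D_\omega(x,y)$. Hence $\sup(-D_\xi)\ge\sup D_\xi$. Exchanging the roles of $X$ and $Y$ gives the opposite inequality.

The function $\delta(x,\cdot)$ is a supremum of Busemann functions plus constants, so it is convex and $1$--Lipschitz. Choose $\xi_n$ with $D_{\xi_n}(x,y)\to\delta(x,y)$. By geodesic completeness there is $y_n$ at distance $1$ from $y$ with $b'_{\xi_n}(y_n)=b'_{\xi_n}(y)+1$. A limit point $q$ of the $y_n$ satisfies $\delta(x,q)=\delta(x,y)+1$. So $\delta(x,\cdot)$ is radial. The formula $\delta=\sup(-D_\xi)$ shows in the same way that $\delta(\cdot,y)$ is radial.

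Finally, geodesic completeness and the density of $\Omega$ give
\[ d'(y_1,y_2)=\sup_{\xi\in\Omega}\big(b'_\xi(y_1)-b'_\xi(y_2)\big). \]
The term in parentheses is $D_\xi(x_1,y_1)-D_\xi(x_2,y_2)+b_\xi(x_1)-b_\xi(x_2)$, which is at most $\delta(x_1,y_1)+\delta(x_2,y_2)+d(x_1,x_2)$. This and the symmetric inequality prove \eqref{E:distortion}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

We prove a slightly stronger statement.

\begin{theorem}\label{T:general}
Assume $(*)$, that $X$ is piecewise flat, and that $\ell_X=\ell_Y$ on the rank one elements of $G$. Then there is a $G$--equivariant isometry from $X$ onto $Y$.
\end{theorem}

\begin{proof}
By Propositions~\ref{P:convex} and~\ref{P:delta}, $\delta$ is convex on $X\times Y$. By \eqref{E:distortion}, it is a proper function of each variable. So $x\mapsto\min_y\delta(x,y)$ is well defined, convex, continuous and $G$--invariant. It is bounded by cocompactness, and therefore constant. The same holds for $y\mapsto\min_x\delta(x,y)$. Both constants equal $\mu=\inf\delta\ge0$. Thus
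\[ Z=\{(x,y)\mid\delta(x,y)=\mu\} \]
is closed, convex and $G$--invariant, and it projects onto both $X$ and $Y$. If $\mu=0$, then \eqref{E:distortion} shows that $Z$ is the graph of an equivariant isometry. We suppose that $\mu>0$ and derive a contradiction.

Fix $x_0\in X$. The fiber $C=\{y\mid(x_0,y)\in Z\}$ is nonempty, compact and convex. We first show:
\begin{equation}\label{E:short}
\text{for every $(x,y)\in Z$ there is $y_0\in C$ with } d'(y_0,y)\le d(x_0,x).
\end{equation}
We may assume $x\ne x_0$. Extend $[x,x_0]$ to a ray, and let $x_T$ be its point at distance $T>d(x_0,x)$ from $x$. Choose $y_T$ with $(x_T,y_T)\in Z$. By \eqref{E:distortion}, $d'(y,y_T)\le T+2\mu$. The geodesic from $(x,y)$ to $(x_T,y_T)$ lies in $Z$. It passes over $x_0$ at a point of $C$ whose distance from $y$ is at most $d(x_0,x)(T+2\mu)/T$. Letting $T\to\infty$ proves \eqref{E:short}.

Next we find a single $\xi\in\Omega$ with
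\begin{equation}\label{E:fiber}
D_\xi(x_0,y)>\mu/2\quad\text{for all }y\in C.
\end{equation}
Let $\epsilon=\mu/8$, and let $y_1,\dots,y_N$ be an $\epsilon$--net in $C$. Put $p_1=y_1$, and let $p_{j+1}$ be the midpoint of $[p_j,y_{j+1}]$. Then $p=p_N$ lies in $C$. There are weights $w_j\ge2^{-N}$ with sum $1$ such that $f(p)\le\sum w_jf(y_j)$ for every convex function $f$. Choose $\xi$ with $D_\xi(x_0,p)>\mu-2^{-N}\epsilon$. The function $D_\xi(x_0,\cdot)$ is convex and is at most $\mu$ on $C$, so $D_\xi(x_0,y_j)>\mu-\epsilon$ for every $j$. As it is $1$--Lipschitz, \eqref{E:fiber} follows.

Now choose $g\in G$ with $\eta=g\xi\ne\xi$, and put $(x,y)=(gx_0,gp)\in Z$. Then $D_\eta(x,y)>\mu/2$. Let $g_n$ have type $(\xi,\eta)$. By Proposition~\ref{P:matching}(b), for every $y_0\in C$,
\[ d'(y_0,g_ny)-d(x_0,g_nx)\to D_\xi(x_0,y_0)+D_\eta(x,y)>\mu. \]
The functions on the left are $1$--Lipschitz in $y_0$, so the convergence is uniform on $C$. For large $n$, the point $(g_nx,g_ny)\in Z$ therefore violates \eqref{E:short}.
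\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $Y\in\M(\Gamma)$ have $\Lambda(Y)=\Lambda(X)$. If $X$ is a line, then $\Gamma\cong\Z$, and by minimality $Y$ is an axis of the generator; so $Y=X$. Otherwise $X$ has no Euclidean factor, since every line in a nontrivial product $\R\times W$ of geodesically complete spaces lies in a flat plane. By Theorem~\ref{T:nofixed}, $(*)$ holds for $G=\Gamma$, and Theorem~\ref{T:general} applies.
\end{proof}

\section{Products and Euclidean factors}\label{sec:products}

\subsection{The isospectral set of a product}

We use two structure theorems. The first is \cite[Theorem 2(i)]{CM3}. The second is \cite[Theorem 6]{Mon}, together with the remark after Corollary 4 there.

\begin{theorem}[Caprace--Monod]\label{T:CM}
For $Y\in\M(\Gamma)$, the dimension of the Euclidean factor of $Y$ is the largest rank of a free abelian subgroup commensurated by $\Gamma$.
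\end{theorem}

\begin{theorem}[Monod]\label{T:Monod}
Let $\Gamma_0$ be a uniform lattice in a finite product of locally compact $\sigma$--compact groups, with dense projection to each factor. Let $\Gamma_0$ act with unbounded orbits on a proper $\CAT(0)$ space $V$ which is not a Euclidean space. Suppose that the action is \emph{reduced}: no unbounded closed convex set $C\ne V$ is at finite Hausdorff distance from each of its translates. Then the action extends to a continuous action of the product, through one of its factors.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:products}]
Put $W=X_1\times\dots\times X_k$. Let $Y\in\M(\Gamma)$ have $\Lambda(Y)=\Lambda(X)$, and write $Y=E'\times W'$ with $E'$ the Euclidean factor. The space $W'$ is a product of finitely many irreducible factors, which isometries permute \cite[Theorem 1.9]{CM1}. Fix a finite index normal subgroup $\Gamma_0\le\Gamma$ which preserves each of these factors and each $X_i$.

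\emph{Step 1: the Euclidean directions.} By Theorem~\ref{T:CM}, $\dim E=\dim E'$, and $\Gamma$ commensurates a free abelian subgroup $L$ of this rank. By the flat torus theorem, $L$ acts as a lattice of translations on a flat $F\subset Y$. All translates of $F$ are parallel to $F$, because $L$ is commensurated. By minimality the parallel set of $F$ is all of $Y$, and comparing dimensions gives $F=E'\times\{w'\}$ for some $w'\in W'$. In the same way, $L$ acts as a lattice of translations on $E\times\{w\}$ for some $w\in W$. Distances in $W$ and $W'$ are distances between such parallel flats, and each of $E\times\{w\}$ and $F$ is at finite Hausdorff distance from an $L$--orbit. So $gw\leftrightarrow gw'$, for $g\in\Gamma$, is a quasi-isometry between $W$ and $W'$.

\emph{Step 2: splitting $W'$.} Let $G_0,G_1,\dots,G_k$ be the closures of the images of $\Gamma_0$ in $\Isom(E),\Isom(X_1),\dots,\Isom(X_k)$. Then $\Gamma_0$ is a uniform lattice in their product, with dense projections.

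Let $V$ be an irreducible factor of $W'$. The action on $V$ is minimal, and has no fixed point at infinity by Theorem~\ref{T:nofixed}. It is reduced. Indeed, if $C$ is as in Theorem~\ref{T:Monod}, then $\partial C$ is nonempty and invariant. Irreducibility then forces $\partial C=\partial V$, by \cite[Proposition 3.6]{CM1} as applied in the proof of \cite[Proposition 4]{CM3}. Geodesic completeness gives $C=V$.

So the action on $V$ extends through some $G_i$. We have $i\ne0$, because $G_0$ is amenable, and an amenable group fixes a point at infinity or preserves a flat \cite{AB}. Collecting factors gives $W'=Y_1\times\dots\times Y_k$, with $G_i$ acting continuously and cocompactly on $Y_i$.

Put $H=G_1\times\dots\times G_k$. The image of $\Gamma_0$ is cocompact in $H$, so by Step 1 the correspondence $hw\leftrightarrow hw'$, for $h\in H$, is a quasi-isometry. Hence $H$ acts properly on $W'$. With Theorem~\ref{T:nofixed}, this shows that $(*)$ holds for the actions of $G_i$ on $X_i$ and $Y_i$.

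\emph{Step 3: matching the factors.} Let $a\in G_i$ have rank one. The group $\Gamma_0$ is a uniform lattice in $\Isom(E)\times H$, so there are $j_n$ with $j_{n+1}-j_n\to\infty$ such that $a^{j_n}\Gamma_0$ converges to a coset $g\Gamma_0$. Write $a^{j_n}\in v_ng\Gamma_0$ with $v_n\to1$, and put $m_n=j_{n+1}-j_n$. Then
\[ v_{n+1}^{-1}a^{m_n}v_n=g\gamma_ng^{-1}\quad\text{for some }\gamma_n\in\Gamma_0. \]
The displacement of a point on an axis of $a$ shows that $\ell_X(\gamma_n)\le m_n\ell_{X_i}(a)+O(1)$. On $Y_i$, the elements on the left move a base point toward $a^+$, and their inverses move it toward $a^-$. So Lemma~\ref{L:limits}(c) gives
\[ \ell_Y(\gamma_n)\ge\ell_{Y_i}(\gamma_n)=m_n\ell_{Y_i}(a)+O(1). \]
Therefore $\ell_{Y_i}(a)\le\ell_{X_i}(a)$. The group $\Gamma_0$ is also a uniform lattice in $\Isom(E')\times H$, and the same argument gives the opposite inequality.

Theorem~\ref{T:general} now provides $G_i$--equivariant isometries $X_i\to Y_i$. Their product $f\colon W\to W'$ is $\Gamma_0$--equivariant. For $\gamma\in\Gamma$, the isometry $f^{-1}\gamma f\gamma^{-1}$ of $W$ commutes with $\Gamma_0$. It thus has bounded displacement and is trivial. So $f$ is $\Gamma$--equivariant.

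\emph{Step 4: the action on $E'$.} We have $\ell_X^2=\ell_E^2+\ell_W^2$, and likewise in $Y$. So $\ell_E=\ell_{E'}$ on $\Gamma$. In particular, we can identify $E'$ with $E$ isometrically so that $L$ acts on both by the same translations. The linear part of $\gamma\in\Gamma$ is determined by how $\gamma$ conjugates the finite index subgroup $L\cap\gamma^{-1}L\gamma$ into $L$. So the two linear parts agree, and $Y=X_u$ for a cocycle $u$ which vanishes on $L$.

Let $\Pi_\gamma$ be the orthogonal projection onto $\ker(A(\gamma)-1)$. The translation length of $v\mapsto A(\gamma)v+b$ is $|\Pi_\gamma b|$. Comparing the lengths of $\lambda\gamma$ for $\lambda\in L$, we get
\[ |\Pi_\gamma(c(\lambda)+c(\gamma)+u(\gamma))|=|\Pi_\gamma(c(\lambda)+c(\gamma))|. \]
The vectors $c(\lambda)$ form a lattice in $E$, so expanding the squares gives $\Pi_\gamma u(\gamma)=0$. This says that $u(\gamma)$ lies in the image of $A(\gamma)-1$, that is, $u$ is a coboundary on $\langle\gamma\rangle$. Thus $[u]\in\K(X)$.

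\emph{Step 5: the converse.} If $[u]\in\K(X)$, then $\Pi_\gamma u(\gamma)=0$ for all $\gamma$. So $X_u$ has the same translation lengths as $X$, and the action on it is free. Also $u$ vanishes on $L$, so it is constant on each coset $L\gamma$. The elements which move $w$ by at most a given amount form finitely many such cosets, so $u$ is bounded on them. It follows that the action on $X_u$ is proper and cocompact, and $X_u\in\M(\Gamma)$.

An equivariant isometry $X_u\to X_{\tilde u}$ induces an isometry of $E$ which commutes with $L$, and so is a translation. Hence $X_u=X_{\tilde u}$ exactly when $\tilde u-u$ is a coboundary. This proves that our map is a bijection.

Finally, a cocycle representing a class in $\K(X)$ vanishes on $\ker A$. If $A(\Gamma)$ is finite, it therefore comes from a finite group and is a coboundary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:classes}]
In case (a), $X$ contains no flat half-plane, so every nontrivial element has rank one.

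In case (b), write $X$ as a product of irreducible cube complexes. These are geodesically complete, so their cocompact automorphism groups act essentially. By \cite[Theorem C]{CS}, some element of $\Gamma$ acts as a rank one isometry on every factor. So $X$ is a rank one product, and $E$ is the product of the factors which are lines. The group $A(\Gamma)$ consists of signed permutation matrices and is finite.

In case (c), Ballmann and Brin \cite{BB} show that $\Gamma$ contains a rank one isometry, or $X$ is a product of two trees, or $X$ is an irreducible thick Euclidean building. A product of two trees is a rank one product with $A(\Gamma)$ finite; when $X=\R^2$ this is Bieberbach's theorem. For a building, Leeb \cite{Leeb} shows that every $Y\in\M(\Gamma)$ is equivariantly homothetic to $X$, and the spectrum fixes the scale.
\end{proof}

\subsection{Isospectral flat complexes}

The group used below belongs to the family introduced by Leary and Minasyan \cite{LM}.

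\begin{proof}[Proof of Theorem~\ref{T:example}]
Identify $\R^4$ with the quaternions $\HH$, and put
\[ q_1=(3+4i)/5,\qquad q_2=(3+4j)/5. \]
These unit quaternions freely generate a free group $F_2$. We recall the standard argument. A reduced word of length $n\ge1$ is $5^{-n}$ times a product of factors $3\pm4i$ and $3\pm4j$, none adjacent to its conjugate. Modulo $5$ the ring $\Z^4\subset\HH$ becomes $M_2(\mathbb F_5)$, and each factor becomes a matrix of rank one. The product of two consecutive factors has real part $-7$ or $9$, so it is nonzero modulo $5$. As all factors have rank one, the whole product is nonzero modulo $5$, and the word is not equal to $1$.

Let
\[ \Gamma=\big\langle\,\Z^4,t_1,t_2\ \big|\ t_\nu(5v)t_\nu^{-1}=5q_\nu v\ \text{ for }v\in\Z^4,\ \nu=1,2\,\big\rangle, \]
and let $\mathcal T$ be its Bass--Serre tree, which is regular of finite valence. Given $\mathbf c=(c_1,c_2)\in\HH^2$, let $\Z^4$ act on $\HH$ by translations and let $t_\nu$ act by $v\mapsto q_\nu v+c_\nu$. Vertex stabilizers act on $\HH$ as lattices of translations, so the diagonal action on $\HH\times\mathcal T$ is free, proper and cocompact. This defines $X_{\mathbf c}\in\Flat(\Gamma)$. The quotient is a flat $4$--torus with two cylinders $(\HH/5\Z^4)\times[0,1]$ attached by covering maps.

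We have $X_{\mathbf c}=(X_{\mathbf 0})_u$, where the cocycle $u$ factors through the quotient $F_2$ of $\Gamma$ and satisfies $u(t_\nu)=c_\nu$. If $\gamma$ has trivial image in $F_2$, then $u(\gamma)=0$. Otherwise $A(\gamma)$ is multiplication by a quaternion other than $1$, so $A(\gamma)-1$ is invertible. In both cases $u$ is a coboundary on $\langle\gamma\rangle$, and therefore $\Lambda(X_{\mathbf c})=\Lambda(X_{\mathbf 0})$.

These cocycles form a space of dimension $8$, in which the coboundaries have dimension $4$. By Theorem~\ref{T:products}, we get a $4$--dimensional family of distinct isospectral elements of $\Flat(\Gamma)$. Since $\mathrm{Aut}(\Gamma)$ is countable, each isometry class of quotients accounts for only countably many of them.
\end{proof}

\section{Open questions}\label{sec:questions}

The rank rigidity conjecture of Ballmann and Buyalo \cite{BBu} predicts that a space in $\Flat(\Gamma)$ is a rank one product unless it has a Euclidean building of dimension at least two as an irreducible factor. We have not treated products involving such buildings, but we expect the Euclidean factor to be the only source of flexibility.

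\begin{conjecture}
Every $X\in\Flat(\Gamma)$ without a Euclidean factor is spectrally rigid.
\end{conjecture}

The function $\delta$ of Section~\ref{sec:delta} exists for any two isospectral spaces satisfying $(*)$, and the proof of Theorem~\ref{T:general} uses piecewise flatness only to know that $\delta$ is convex. A positive answer to the following question would therefore prove the conjecture of Burns and Katok.

\begin{question}
Is $\delta$ convex on $X\times Y$ whenever $X$ and $Y$ are the universal covers of closed negatively curved manifolds with the same marked length spectrum?
\end{question}

Our argument does not answer this, since it depends on the freedom to choose how a geodesic continues through a singularity.

\begin{thebibliography}{DELS21}

\bibitem[AB98]{AB} S. Adams and W. Ballmann, Amenable isometry groups of Hadamard spaces, \emph{Math. Ann.} 312 (1998).

\bibitem[Bal95]{Bal} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, DMV Seminar 25, Birkh\"auser, 1995.

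\bibitem[BB95]{BB} W. Ballmann and M. Brin, Orbihedra of nonpositive curvature, \emph{Publ. Math. IH\'ES} 82 (1995).

\bibitem[BB08]{BBu} W. Ballmann and S. Buyalo, Periodic rank one geodesics in Hadamard spaces, \emph{Contemp. Math.} 469 (2008).

\bibitem[BL18]{BL} A. Bankovic and C. J. Leininger, Marked-length-spectral rigidity for flat metrics, \emph{Trans. Amer. Math. Soc.} 370 (2018); arXiv:1504.01159.

\bibitem[BF09]{BF} M. Bestvina and K. Fujiwara, A characterization of higher rank symmetric spaces via bounded cohomology, \emph{Geom. Funct. Anal.} 19 (2009).

\bibitem[BF21]{BeF} J. Beyrer and E. Fioravanti, Cross ratios on $\CAT(0)$ cube complexes and marked length-spectrum rigidity, \emph{J. London Math. Soc.} 104 (2021).

\bibitem[Bis15]{Bis} K. Biswas, On Moebius and conformal maps between boundaries of $\CAT(-1)$ spaces, \emph{Ann. Inst. Fourier} 65 (2015).

\bibitem[Bou96]{Bou} M. Bourdon, Sur le birapport au bord des $\CAT(-1)$-espaces, \emph{Publ. Math. IH\'ES} 83 (1996).

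\bibitem[BH99]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BK85]{BK} K. Burns and A. Katok, Manifolds with non-positive curvature, \emph{Ergodic Theory Dynam. Systems} 5 (1985).

\bibitem[CM09a]{CM1} P.-E. Caprace and N. Monod, Isometry groups of non-positively curved spaces: structure theory, \emph{J. Topol.} 2 (2009).

\bibitem[CM09b]{CM2} P.-E. Caprace and N. Monod, Isometry groups of non-positively curved spaces: discrete subgroups, \emph{J. Topol.} 2 (2009).

\bibitem[CM19]{CM3} P.-E. Caprace and N. Monod, Erratum and addenda to ``Isometry groups of non-positively curved spaces: discrete subgroups'', arXiv:1908.10216.

\bibitem[CS11]{CS} P.-E. Caprace and M. Sageev, Rank rigidity for $\CAT(0)$ cube complexes, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem[CM13]{ChM} R. Charney and M. Margolis, Length functions of 2-dimensional right-angled Artin groups, \emph{Geom. Dedicata} 166 (2013).

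\bibitem[CS15]{ChS} R. Charney and H. Sultan, Contracting boundaries of $\CAT(0)$ spaces, \emph{J. Topol.} 8 (2015).

\bibitem[Con18]{Con} D. Constantine, Marked length spectrum rigidity in nonpositive curvature with singularities, \emph{Indiana Univ. Math. J.} 67 (2018).

\bibitem[CL19]{CL} D. Constantine and J.-F. Lafont, Marked length rigidity for Fuchsian buildings, \emph{Ergodic Theory Dynam. Systems} 39 (2019).

\bibitem[Cro90]{Croke} C. Croke, Rigidity for surfaces of nonpositive curvature, \emph{Comment. Math. Helv.} 65 (1990).

\bibitem[CFF92]{CFF} C. Croke, A. Fathi and J. Feldman, The marked length-spectrum of a surface of nonpositive curvature, \emph{Topology} 31 (1992).

\bibitem[CM87]{CuM} M. Culler and J. Morgan, Group actions on $\R$-trees, \emph{Proc. London Math. Soc.} 55 (1987).

\bibitem[DELS21]{DELS} M. Duchin, V. Erlandsson, C. J. Leininger and C. Sadanand, You can hear the shape of a billiard table: symbolic dynamics and rigidity for flat surfaces, \emph{Comment. Math. Helv.} 96 (2021).

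\bibitem[DLR10]{DLR} M. Duchin, C. J. Leininger and K. Rafi, Length spectra and degeneration of flat metrics, \emph{Invent. Math.} 182 (2010).

\bibitem[GL19]{GL} C. Guillarmou and T. Lefeuvre, The marked length spectrum of Anosov manifolds, \emph{Ann. of Math.} 190 (2019).

\bibitem[GLP25]{GLP} C. Guillarmou, T. Lefeuvre and G. Paternain, Marked length spectrum rigidity for Anosov surfaces, \emph{Duke Math. J.} 174 (2025).

\bibitem[Ham99]{Ham} U. Hamenst\"adt, Cocycles, symplectic structures and intersection, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem[HP97]{HP} S. Hersonsky and F. Paulin, On the rigidity of discrete isometry groups of negatively curved spaces, \emph{Comment. Math. Helv.} 72 (1997).

\bibitem[IM20]{IM} M. Incerti-Medici, Circumcenter extension maps for non-positively curved spaces, arXiv:2001.11472.

\bibitem[LM21]{LM} I. Leary and A. Minasyan, Commensurating HNN extensions: nonpositive curvature and biautomaticity, \emph{Geom. Topol.} 25 (2021).

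\bibitem[Lee00]{Leeb} B. Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften 326, 2000.

\bibitem[LN19]{LN} A. Lytchak and K. Nagano, Geodesically complete spaces with an upper curvature bound, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem[Mon06]{Mon} N. Monod, Superrigidity for irreducible lattices and geometric splitting, \emph{J. Amer. Math. Soc.} 19 (2006).

\bibitem[Ota90]{Otal} J.-P. Otal, Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative, \emph{Ann. of Math.} 131 (1990).

\bibitem[Ric17]{Ricks} R. Ricks, Flat strips, Bowen--Margulis measures, and mixing of the geodesic flow for rank one $\CAT(0)$ spaces, \emph{Ergodic Theory Dynam. Systems} 37 (2017).

\bibitem[Wu23]{Wu} Y. Wu, Marked length spectrum rigidity for surface amalgams, arXiv:2310.09968.

\end{thebibliography}

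\end{document}
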